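\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\tf}{\tilde f}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Soliton resolution in the energy space for the KP-I flow on the cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the KP-I equation on $\R\times(\R/2\pi\Z)$ with arbitrary data of finite energy. We prove that in every region $x>\eps t$ the solution splits, as $t\to\infty$, into multi-solitons and a remainder which is small in $L^q$, $2<q<6$. No smallness, decay or spectral assumption is made. When the eigenvalues of the data are nondegenerate, the solitons are explicit travelling waves with explicit speeds. As an application we describe the long time behavior near the orbitally stable KdV solitons.
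\end{abstract}
\maketitle

\section{Introduction}
We study the KP-I equation
\begin{equation}\label{KP}
\partial_tu+6u\partial_xu+\partial_x^3u-3\partial_x^{-1}\partial_y^2u=0,\qquad x\in\R,\quad y\in\T=\R/2\pi\Z .
\end{equation}
Its energy space $Z^1$ consists of the real functions such that $u$, $\partial_xu$ and $\partial_x^{-1}\partial_yu$ belong to $L^2$. It embeds in $L^\infty_yL^2_x\cap L^2_yL^\infty_x$ and in $L^q$ for $2\le q\le6$, and compactly in $L^q_{loc}$ for $q<6$. We write $M(u)=\|u\|_{L^2}^2$. Global solutions were constructed by Ionescu and Kenig \cite{IK} in a smaller space, and then by Robert in $Z^1$.

\begin{theorem}[\cite{Ro}]\label{gwp}
Equation \eqref{KP} is globally well-posed in $Z^1$. The flow is continuous, propagates regularity in $x$, and conserves the mass $M$ and the energy. In particular every solution is bounded in $Z^1$.
\end{theorem}

The KdV soliton $Q_\kappa(x-4\kappa^2t)$, where $Q_\kappa=2\kappa^2\cosh^{-2}(\kappa x)$, solves \eqref{KP}. Rousset and Tzvetkov determined when it is stable.

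\begin{theorem}[\cite{RT1,RT}, see also \cite{Ro}]\label{orb}
$Q_\kappa$ is orbitally stable in $Z^1$ if $\kappa<1$ and orbitally unstable if $\kappa>1$.
\end{theorem}

The value $\kappa=1$ corresponds to the speed $4/\sqrt3$ of \cite{RT} and was treated by Yamazaki \cite{Y}. Theorem~\ref{orb} does not say what the solutions become, in either case. For KdV \cite{MM} and KP-II \cite{MT} the soliton is asymptotically stable, and the proofs use that all linear waves travel to the left. For \eqref{KP} the group velocity $3n^2/\xi^2-3\xi^2$ takes every real value, so part of the radiation accompanies any soliton.

There are also many more solitons. For $k\in\C_+=\{\im k>0\}$, let $l=\sqrt{k^2+1}$ with $\im l\ge0$, and set
\[
S_k=2\partial_x^2\log\Big(\cosh\big(x\im(k-l)\big)+\frac{2\sqrt{\im k\,\im l}}{|k-\bar l|}\cos\big(x\re(k-l)+y\big)\Big).
\]
This is the profile of a wave travelling in $x$ and $y$, the lump chain of \cite{Za,LGZZ}. Its speed in $x$ and its mass are
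\begin{equation}\label{mu}
v(k)=\frac{4\im(l^3-k^3)}{\im(k-l)}>0,\qquad
\mu(k)=\frac{32\pi}3\im(l^3-k^3)=16\pi\int_0^1\im\sqrt{k^2+s}\,ds .
\end{equation}
For $\kappa<1$ we have $S_{i\kappa}=Q_\kappa$, and $S_k\to Q_\kappa$ in $Z^1$ as $k\to i\kappa$. Hence the family of KdV solitons is not asymptotically stable. The right question is whether solutions resolve into the larger family, and we shall answer it for all data in $Z^1$.

Let $L=-i\partial_y-\partial_x^2-u$ be the Lax operator and $L^2_b=e^{-bx}L^2(\R\times\T)$. We call $k\in\C_+$ an \emph{eigenvalue of $u$} if $k^2$ is an eigenvalue of $L$ on $L^2_b$ for $b$ slightly smaller than $\im k$. The eigenvalues $k_\alpha$, which we repeat according to algebraic multiplicity, form a discrete subset of $\C_+$ and are conserved by the flow.

\begin{theorem}\label{mass}
For every real $u\in L^2\cap L^3$ we have $\sum_\alpha\mu(k_\alpha)\le M(u)$.
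\end{theorem}

We say that $U\in Z^1$ is a \emph{multi-soliton} if equality holds. The proof of Theorem~\ref{mass} shows that this means that nothing is left of $U$ once its eigenvalues are removed by Darboux transformations. A multi-soliton without eigenvalue is zero, and one with a single eigenvalue $k$ is a translate of $S_k$ (Lemma~\ref{one}). Here is our main result.

\begin{theorem}\label{main}
Let $u$ be the solution of \eqref{KP} with data $u_0\in Z^1$, and let $t_j\to+\infty$.

(i) If $\liminf x_j/t_j>0$ and $u(t_j,\cdot+x_j)\rightharpoonup U$ in $Z^1$, then $U$ is a multi-soliton whose eigenvalues are among those of $u_0$. Its transmission coefficient is the reflectionless product \eqref{prod}.

(ii) After extraction, there are multi-solitons $U^\alpha$ (possibly zero) and centers $x_j^\alpha$, with $|x_j^\alpha-x_j^\beta|\to\infty$ for $\alpha\ne\beta$, such that for all $\eps>0$ and $2<q<6$,
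\[
\lim_{A\to\infty}\limsup_{j\to\infty}\Big\|u(t_j)-\sum_{\alpha\le A}U^\alpha(\cdot-x_j^\alpha)\Big\|_{L^q(x>\eps t_j)}=0 .
\]
\end{theorem}

In particular, a solution without eigenvalues tends to zero in $L^q(x>\eps t)$, whatever its size. Solitons may form bound states \cite{LGZZ}, so an assumption is needed to split the $U^\alpha$ further. We call $u_0$ \emph{nondegenerate} if its eigenvalues are simple, none lies on the segment $(0,i]$, and for $\alpha\ne\beta$ we have $k_\alpha^2-k_\beta^2\notin\Z$ and $v(k_\alpha)\ne v(k_\beta)$. There may be infinitely many of them.

\begin{theorem}\label{nondeg}
If $u_0\in Z^1$ is nondegenerate, there are $x_\alpha(t)$, $y_\alpha(t)$ with $x_\alpha(t)/t\to v(k_\alpha)$ such that for all $\eps>0$ and $2<q<6$,
\[
\lim_{A\to\infty}\limsup_{t\to+\infty}\Big\|u(t)-\sum_{\alpha\le A}S_{k_\alpha}\big(\cdot-x_\alpha(t),\cdot-y_\alpha(t)\big)\Big\|_{L^q(x>\eps t)}=0 .
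\]
\end{theorem}

\begin{cor}\label{near}
Let $0<\kappa<1$ and let $\|u_0-Q_\kappa\|_{Z^1}$ be small. Then $u_0$ has exactly one eigenvalue $k_0$ near $i\kappa$. There is $x(t)$ such that every weak limit of $u(t,\cdot+x(t))$ as $t\to+\infty$ is a multi-soliton close to $Q_\kappa$ having $k_0$ as an eigenvalue. If $u_0$ is nondegenerate, or has no other eigenvalue, then $u(t,\cdot+x(t),\cdot+y(t))\rightharpoonup S_{k_0}$ for suitable $x(t)$, $y(t)$.
\end{cor}

As in \cite{MM,MT}, we do not treat the region $x\le o(t)$ and we do not prove that the remainder scatters. We also leave open whether nondegeneracy is generic. Theorem~\ref{main} does not use it.

Earlier long time results for KP-I concern the plane: asymptotics for small localized data \cite{DLP}, and local decay for large data by virial estimates \cite{MMPP}. For the Benjamin--Ono equation, soliton resolution was recently deduced from an explicit formula \cite{GGM}. We know of no such formula for \eqref{KP}. The principle that limit points are reflectionless comes from Remling's theorem on translates of Jacobi matrices \cite{Re}, and Kotani \cite{Ko} applied it to KdV flows. Our Jost solutions are a periodic version of those of the inverse scattering theory of KP-I (see \cite{Zh}), and we build them with perturbation determinants in the spirit of \cite{KVZ}.

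The proof of Theorem~\ref{main} relies on the Green function of $L$ between two distant points of space-time. It is a sum of exponentials, one for each transverse Fourier mode, and self-adjointness bounds its minors on the real axis. A Phragm\'en--Lindel\"of argument then shows that a limit profile carries no continuous spectral data, except possibly at the points where linear waves have the speed of the profile. A point mass there would be an analogue of the rogue waves of infinite order of \cite{BLM}. We exclude it by a Wronskian argument at the scale $t^{-1/2}$.

Section~\ref{s2} contains the spectral preliminaries. Theorems~\ref{mass} and \ref{main} are proved in Sections~\ref{s3} and \ref{s4}, and the remaining statements in Section~\ref{s5}.

\section{The Lax operator}\label{s2}
Potentials are real and belong to a bounded subset of $L^2\cap L^3$, on which the constants $C,N$ may depend. We denote by $\bar u(x)$ the mean of $u$ in $y$, and we write $\langle F,g\rangle=\iint F\overline g$ and $F[g]=\iint Fg$.

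\subsection{Weighted resolvents}
For $E\in\C$ and $n\in\Z$, let $k_n=\sqrt{E-n}$ with $b_n=\im k_n\ge0$. We refer to $n$ as a \emph{channel}. If $b>0$ differs from all the $b_n$, the free resolvent $R^0_b(E)$ on $L^2_b$ is conjugate to the Fourier multiplier $\mathfrak g=\big((\xi+ib-k_n)(\xi+ib+k_n)\big)^{-1}$. The larger of the two factors is at least $\max(|k_n|,b)$, so for $p>2$,
\begin{equation}\label{symb}
\|\mathfrak g\|_{L^p(\R\times\Z)}^p\lesssim\sum_n(|k_n|+b)^{-p}|b-b_n|^{1-p}.
\end{equation}
We use the Schatten classes $\mathfrak S_p$ and the regularized determinants of \cite{Si}. By the Kato--Seiler--Simon inequality, $\|uR_b^0\|_{\mathfrak S_p}\lesssim\|u\|_{L^p}\|\mathfrak g\|_{L^p}$. Hence the resolvent $R_b=R_b^0(1-uR_b^0)^{-1}$ of $L$ is meromorphic in $E$. It maps $L^2_b$ into $e^{-bx}(C_yL^2_x\cap L^2_yH^1_x)$. Neither its kernel nor $\det_3(1-uR^0_b)$ changes while $b$ does not cross some $b_n$.

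Now let $E=k^2$, $k\in\C_+$, and $\dd=\im k/\langle k\rangle^2$. Viewing $n$ as a real variable we have $\partial_nb_n=b_n/(2|E-n|)$. So the weights $b^\pm=e^{\pm1/(4\langle k\rangle^2)}\im k$ are at distance $\gtrsim\dd$ from all the $b_n$, and only $b_0$ lies between them. We set
\[
R^\pm=R_{b^\pm}(k^2),\qquad D^\pm(k)=\det\nolimits_3\big(1-uR^0_{b^\pm}(k^2)\big),\qquad D=D^- .
\]
The zeros of $D$ are the eigenvalues of $u$, with their multiplicities. Conjugating by $e^{iy}$ gives $D^+(k)=D(\sqrt{k^2-1})$. By \eqref{symb} and Carleman's inequality,
\begin{equation}\label{crude}
\log^+|D^\pm|+\log^+\|D^\pm R^\pm\|\le C\dd^{-N}.
\end{equation}
If $\re k^2\to-\infty$ with $\im k^2$ bounded, the sum in \eqref{symb} with $p=5/2$ is $O(1/\im k)$. Since $\mathfrak S_{5/2}\subset\mathfrak S_3$, in this regime
\begin{equation}\label{large}
\log D(k)=O\big((\im k)^{-6/5}\big).
\end{equation}
We also need the following bound for a fixed $u$:
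\begin{equation}\label{small}
\log|D(k)|\le o(|k|^{-3})\qquad\text{as }k\to0,\quad|\arg k-\pi/2|<\pi/4 .
\end{equation}
To see it, replace $uR^0$ by $|u|^{1/2}R^0|u|^{1/2}\operatorname{sgn}u=A_0+A_1$, where $A_0$ is the part of channel $0$. Weyl's inequality, applied to a convex function comparable to $\min(s^2,s^3)$, gives $\log|D|\lesssim\|A_0\|_{\mathfrak S_2}^2+\|A_1\|_{\mathfrak S_3}^3$. The second term is $O(|k|^{-2})$ by \eqref{symb}. The first is at most $C|k|^{-2}\iint h(x)h(x')e^{-c|k||x-x'|}$, where $h\in L^2(\R)$ is the mean of $|u|$. This is $o(|k|^{-3})$ by Plancherel.

We call a family of functions $F$ on $\C_+$ \emph{tame} if $\iint\dd^N\log^+\|F\|\le C$ uniformly, for some $N$. Sums and products of tame families are tame. By \eqref{crude}, \eqref{large} and Jensen's formula, $1/D^\pm$ and $R^\pm$ are tame.

Suppose that a bounded sequence $u_j$ converges to $U$ in $L^3_{loc}$. After extraction the determinants converge, to limits which do not vanish identically by \eqref{large}. Away from the zeros of these limits, $(1-u_jR^0_{b^\pm})^{-1}$ is bounded. As $u_jR^0_{b^\pm}\to UR^0_{b^\pm}$ strongly, it follows that $R^\pm_U$ exists there and that $R^\pm_{u_j}\to R^\pm_U$ strongly. In what follows, limits of meromorphic functions are always taken in this sense: along a subsequence, and locally uniformly off a discrete set.

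\subsection{Jost solutions}
Let $e=e^{ikx}$, $e^*=e^{-ikx}$, $c=i/(4\pi k)$ and $u_\pm=u1_{\pm x>0}$. With $\hat u$ the unitary Fourier transform, we define the \emph{transmission coefficient}
\begin{equation}\label{a}
a(u;k)=e^{-\mathfrak q(k)}\frac{D^-(k)}{D^+(k)},\qquad
\mathfrak q(k)=c\sum_n\int\frac{\xi^2|\hat u(\xi,n)|^2}{\xi^4-(n+2k\xi)^2}\,d\xi ,
\end{equation}
and the functions
\[
f[u]=(1+R^+_uu_-)(1+R^-_{u_+}u_+)e,\qquad f^*[u]=e^*(1+u_+R^+_{u_+})(1+u_-R_u^-).
\]
Each resolvent acts here on its own weighted space. The denominator in $\mathfrak q$ has modulus at least $4\xi^2(\im k)^2$. Thus $a^{\pm1}$ are tame, and so are $f,f^*$ in $L^2_{loc}$. By dominated convergence,
\begin{equation}\label{qas}
\mathfrak q(i\kappa)=\frac{M(u)+o(1)}{16\pi\kappa^3}\quad(\kappa\to\infty),\qquad \mathfrak q(k)=o(|k|^{-3})\ \text{ in the regime \eqref{small}}.
\end{equation}
The functions $f,f^*$ are continuous under the local convergence just described, and $f[0]=e$, $f^*[0]=e^*$.

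\begin{lem}\label{jost}
Let $u^s=u(\cdot+s)$ and $\Lambda_s=\exp\big(iks+\frac i{2k}\int_0^s\bar u\big)\,a(u^s_+;k)$. The functions
\[
\psi=\Lambda_s\,f[u^s](x-s,y),\qquad\psi^*=\Lambda_s^{-1}f^*[u^s](x-s,y)
\]
do not depend on $s$, and $R^--R^+=c\,\psi\otimes\psi^*$. Moreover $\psi$ and $a\psi^*$ are holomorphic where $D^+\ne0$, while $\psi/a$ and $\psi^*$ are holomorphic where $D^-\ne0$.
\end{lem}

\begin{proof}
By density we may take $u\in C_c^\infty$. For the free resolvents, $R^{0,-}-R^{0,+}=c\,e\otimes e^*$. Set $\psi^\pm=(1+R^\pm u)e$ and $\psi^{*\pm}=e^*(1+uR^\pm)$. The resolvent identity gives
\[
R^--R^+=c\,\psi^+\otimes\psi^{*-},\qquad\psi^+=\alpha\psi^-,\qquad\psi^{*+}=\alpha\psi^{*-},\qquad\alpha=1-c\,e^*[u\psi^+].
\]
The operators $A^\pm=uR^{0,\pm}$ differ by rank one, so
\[
D^-/D^+=\alpha\exp\Big(\tr(A^--A^+)+\tfrac12\tr\big((A^--A^+)(A^-+A^+)\big)\Big).
\]
The first trace is $\frac i{2k}\int\bar u$. The second term equals $\mathfrak q$ after symmetrizing in $(\xi,n)\to-(\xi,n)$. Hence $\alpha=\exp(-\frac i{2k}\int\bar u)\,a$. Finally,
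\[
\psi^+_u=(1+R_u^+u_-)\psi^+_{u_+}=\alpha(u_+)f[u],\qquad\psi^{*-}_u=\psi^{*-}_{u_+}(1+u_-R^-_u)=\alpha(u_+)^{-1}f^*[u].
\]
Applying this to $u^s$, we find that $\psi=\exp(\frac i{2k}\int_0^\infty\bar u)\psi^+$ and $\psi^*=\exp(-\frac i{2k}\int_0^\infty\bar u)\psi^{*-}$. All the claims follow.
\end{proof}

\subsection{Time evolution}
Let $u$ solve \eqref{KP} in $Z^1$. Since $u(t)\in L^2_yL^\infty_x$, it is an infinitesimally bounded perturbation of the free operator, and $L$ is self-adjoint on $L^2$. We denote its resolvent by $R(E)$, $E\notin\R$. Weak convergence in $Z^1$ implies strong resolvent convergence.

Define $\Phi$ by $\Phi_x=\bar u$, $\Phi_t=-\frac1{2\pi}\int(u_{xx}+3u^2)\,dy$ and $\Phi(0,0)=0$. Averaging $\Phi$ over an $x$-interval of length $1+|t-t'|$, we get
\begin{equation}\label{Phi}
|\Phi(t,x)-\Phi(t',x')|\lesssim(1+|t-t'|+|x-x'|)^{1/2}.
\end{equation}
For a point $p=(t_p,x_p)$ we set $u^p=u(t_p,\cdot+x_p)$ and
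\[
\Theta(p;k)=kx_p+4k^3t_p+\frac{\Phi(p)}{2k},\qquad\delta(p;k)=a(u^p_+;k).
\]
From now on we normalize the Jost solutions by
\begin{equation}\label{norm}
\psi(t_p,\cdot+x_p)=e^{i\Theta(p)}\delta(p)f[u^p],\qquad\psi^*(t_p,\cdot+x_p)=e^{-i\Theta(p)}\delta(p)^{-1}f^*[u^p].
\end{equation}
We call a sequence of points $p_j$ \emph{free} if $u^{p_j}\rightharpoonup0$. Since the mass is finite, free sequences exist with $t\to\pm\infty$ and any prescribed limit of $x/t$.

Assume first that $\hat u_0$ has compact support in $\{\xi\neq0\}$. Such data are dense in $Z^1$. By Theorem~\ref{gwp} and the usual energy estimates on $y$-derivatives, $u$ and $\partial_x^{-1}u_y$ are then continuous with values in $H^\infty$. Let $\cU(t,s)$ be the unitary propagator of the second Lax equation
\[
F_t=-4F_{xxx}-6uF_x-3u_xF+3i(\partial_x^{-1}u_y)F .
\]
It intertwines $L(s)$ and $L(t)$. For a weight $\rho(t,x)$ we have Kato's identity
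\begin{equation}\label{kato}
\frac d{dt}\iint\rho|F|^2=\iint(\rho_t+4\rho_{xxx}+6u\rho_x)|F|^2-12\iint\rho_x|F_x|^2 .
\end{equation}
If $|\rho_{xx}|\le C\rho_x$, the bound on $u$ in $L^\infty_yL^2_x$ gives
\begin{equation}\label{gn}
\iint|u|\rho_x|F|^2\le\iint\rho_x|F_x|^2+C'\iint\rho_x|F|^2 .
\end{equation}
Hence for $t\ge s$ and $b>0$, $\cU(t,s)$ is bounded on $L^2_b$ and intertwines the resolvents $R_b$.

\begin{lem}\label{evol}
The eigenvalues and their multiplicities are conserved, and $\cU(t,s)\psi(s)=\psi(t)$ for $t\ge s$.
\end{lem}

\begin{proof}
For small $t-s>0$, $\cU(t,s)$ is injective on a given generalized eigenspace of $L(s)$, and it maps it into that of $L(t)$. The zeros of $D$ are thus locally constant to the right in time. Being continuous, they are constant.

By Lemma~\ref{jost} and the intertwining, $\cU(t,s)\psi(s)=\lambda\psi(t)$ for a scalar $\lambda$. Translate this identity by $x_0\to+\infty$. The propagator tends weakly to the free one, $f\to e$ in $L^2_{b^-}+L^2_{b^+}$, $\delta\to1$, and $\Theta(t,x_0)-\Theta(s,x_0)\to4k^3(t-s)$. Hence $\lambda=1$.
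\end{proof}

For general data we define $\cU(t,s)$ as a weak limit of the propagators of smooth approximations. Lemma~\ref{evol} and the intertwining pass to the limit. So do the estimates of Section~\ref{green}, whose proofs use the smooth propagators but whose constants depend on $u$ only through its $Z^1$ bound and, in Lemma~\ref{minors}, the position of the poles of $R_B$.

\section{Proof of the mass inequality}\label{s3}
By density and Hurwitz's theorem, Theorem~\ref{mass} follows from the next lemma, which uses the binary Darboux transformation \cite{MS}.

Let $u\in C_c^\infty$ and fix finitely many of its eigenvalues. A generalized eigenfunction $\varphi$ for $E=k_\alpha^2$ is smooth and yields the solution $\Psi=e^{-iEy}\sum_r(-iy)^r(L-E)^r\varphi/r!$ of $i\Psi_y+\Psi_{xx}+u\Psi=0$ on $\R^2$. Let $\cE$ be the span of these solutions, and let $\Psi$ now denote a row vector forming a basis of $\cE$. Set $\Gamma=\int_x^\infty\Psi^\dagger\Psi\,dx'$ and $F=\log\det\Gamma$.

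\begin{lem}\label{darboux}
The function $w=u+2F_{xx}$ is smooth and $2\pi$-periodic in $y$, and $M(w)\le M(u)-\sum\mu(k_\alpha)$, the sum being over the chosen eigenvalues.
\end{lem}

\begin{proof}
The shift $y\to y+2\pi$ acts on $\cE$ and splits it into generalized eigenspaces $\cE_E$ with multipliers $e^{-2\pi iE}$. In particular $F_x$ and $F_y$ are periodic. On either side of the support of $u$, an element of $\cE_E$ is a series of terms $P(x,y)e^{i\zeta x-i\zeta^2y}$, with $\zeta^2\in E+\Z$ and $P$ polynomial. On the right, $\im\zeta>0$, and the series of a nonzero element is nontrivial. Otherwise it would give an eigenfunction in $L^2_b$ for arbitrarily large $b$, contradicting \eqref{large}. Hence $\Gamma>0$.

Let $K_{rs}=\partial_x^r\Psi\,\Gamma^{-1}\partial_x^s\Psi^\dagger$. We have $F_x=-K_{00}$ and
\[
\partial_xK_{rs}=K_{r+1,s}+K_{r,s+1}+K_{r0}K_{0s},\qquad\Gamma_y=i(\Psi_x^\dagger\Psi-\Psi^\dagger\Psi_x).
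\]
A direct computation with these rules gives
\begin{equation}\label{id}
w^2-u^2=2F_{yy}-\tfrac23\,\partial_x\mathcal J,\qquad\mathcal J=4(K_{20}-K_{11}+K_{02})+6uK_{00}+F_{xxx}.
\end{equation}

We compute the limits of $\mathcal J$. Filter each $\cE_E$ by the rate of decay at $+\infty$, and let $\zeta_i^+$ be the leading exponents, counted with the dimensions of the graded pieces. The translates of an $r$-dimensional space of polynomials converge to the space of polynomials of degree less than $r$. Hence, as $x\to+\infty$, the translates of $\cE$ converge in $H^3(0,\infty)$ to a translation invariant space with exponents $\zeta_i^+$, uniformly for $y\in[0,2\pi]$. On such a space $F_{xxx}=0$, and an integration by parts gives $\mathcal J=2\re\tr(-4\partial_x^3)$. Thus $\mathcal J\to-8\sum\im(\zeta_i^+)^3$.

At $-\infty$ we filter by the rate of growth and obtain exponents $\zeta_i^-$ with $\im\zeta_i^->0$. There may remain elements without exponential growth, but only for real $E$, since $L$ is self-adjoint. On the left, they are polynomials in $x$ with almost periodic coefficients, up to decaying terms. Normalized in $L^2(x,\infty)$, they tend to zero near $x$ with their derivatives, so they do not contribute. Thus $\mathcal J\to-8\sum\im(\zeta_i^-)^3$, and \eqref{id} yields
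\[
M(u)-M(w)=\frac{32\pi}3\Big(\sum\im(\zeta_i^-)^3-\sum\im(\zeta_i^+)^3\Big).
\]
Each generator of $\cE_E$ lies in some $L^2_{b'}$. So for $b>0$ outside a discrete set, $\cE_E$ is the sum of the subspace decaying faster than $e^{-bx}$ at $+\infty$ and of the subspace growing more slowly than $e^{-bx}$ at $-\infty$. Counting the exponents of $\cE_E$ only, we get
\[
\dim(\cE_E\cap L^2_b)=\#\{\im\zeta_i^+>b\}-\#\{\im\zeta_i^->b\}.
\]
For $\zeta^2\in E+\Z$, $\im\zeta^3$ is the decreasing function $h_E(b)=3(\im E)^2/(4b)-b^3$ of $b=\im\zeta$. Therefore
\[
M(u)-M(w)=\frac{32\pi}3\sum_E\int_0^\infty\dim(\cE_E\cap L^2_b)\,|h_E'(b)|\,db .
\]
An eigenvalue $k_\alpha$ contributes its multiplicity to this dimension for $\im l_\alpha<b<\im k_\alpha$. The lemma follows from \eqref{mu}.
\end{proof}

Theorem~\ref{mass} allows us to define, for any potential,
\begin{equation}\label{prod}
A(k)=\prod_\alpha\frac{(k-k_\alpha)(k-\bar l_\alpha)}{(k-\bar k_\alpha)(k-l_\alpha)}\,e^{2i\im(k_\alpha-l_\alpha)/k}
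=\exp\int\frac{i\,d\sigma(\zeta)}{k(k-\zeta)(k-\bar\zeta)} .
\end{equation}
Here $\sigma$ is the sum of the images of the measures $\im\sqrt{k_\alpha^2+s}\,ds$ under the maps $s\mapsto\sqrt{k_\alpha^2+s}$, $0\le s\le1$. Its total mass is $\sum\mu(k_\alpha)/16\pi$, it has no atom, and $\im\zeta$ is bounded on its support. By \eqref{a}, $A$ has the same zeros and poles in $\C_+$ as $a$. The integral formula shows that $A^{\pm1}$ are tame, that
\begin{equation}\label{Aas}
\log A(i\kappa)=-\frac{\sum\mu(k_\alpha)+o(1)}{16\pi\kappa^3}\qquad(\kappa\to\infty),
\end{equation}
and that the mean of $|\log|A||$ over the part $r<|k|<2r$ of the sector in \eqref{small} is $o(r^{-3})$ as $r\to0$.

We call a meromorphic function \emph{pure} at a real point if, near this point, it is a quotient of Blaschke products times a function which is holomorphic across the real axis and unimodular on it. The function $A$ is pure at every real $k\ne0$. Indeed, the zeros and poles close to $k$ have imaginary part $O(\mu(k_\alpha))$. Once their Blaschke factors are removed, the logarithm of the $\alpha$-th factor is $O(\mu(k_\alpha))$ near $k$.

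\section{Proof of the resolution theorem}\label{s4}
Let $U$ be as in Theorem~\ref{main}(i), and $p_j=(t_j,x_j)$. The flux of mass is bounded in $L^1$ by the $Z^1$ norm. Using a cut-off at the scale $Vt_j$ on $[0,t_j]$, we get $\iint_{x>Vt_j}u^2(t_j)\le C/V+o(1)$. So $U=0$ if $x_j/t_j$ is unbounded, and we may assume that $x_j/t_j\to v\in(0,\infty)$.

By Lemma~\ref{evol} and Hurwitz's theorem, the resolvents $R^-$ of $u^{p_j}$ are bounded away from the eigenvalues of $u_0$. Their Riesz projections converge strongly. Thus the eigenvalues of $U$ are among those of $u_0$, with no larger multiplicities.

Passing to the limit in Lemma~\ref{jost}, we see that $\delta(t_j,x_j+s)\to\delta^+\,a(U^s_+)$, where $\delta^+\not\equiv0$ does not depend on $s$. Therefore, if $s_j\to\infty$ slowly enough, the sequences $p_j^\pm=(t_j,x_j\pm s_j)$ are free and
\begin{equation}\label{sides}
\delta(p_j^\pm)\to\delta^\pm,\qquad\delta^-/\delta^+=a(U).
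\end{equation}
Our main task is to show that $a(U;\cdot)$ is pure at every real $k\ne0$.

\subsection{Some function theory}
Fix $E_0\in\R$ and a small disc $\Delta$ centered at $E_0$, which we shall shrink finitely many times. Let $\Delta^+$ be its upper half, $\eta=\im E$, $z=E-E_0$ and $P(z)=\im(-1/z)$. A family on $\Delta$ or $\Delta^+$ is tame if $\iint|\eta|^N\log^+|F|\le C$. This is the case for a tame family on $\C_+$ composed with $k_n(E)$.

We call a family of holomorphic functions on $\Delta^+$ \emph{controlled} if $|F|\le C|O|$, where $O$ is a product of boundedly many holomorphic functions on $\C_+$ with real part at least $1$, and $|O(i)|\le C$. This notion is stable under sums, products and limits. It implies $|F|+|F'|\le C\eta^{-N}$.

\begin{lem}\label{PL}
(i) A tame family of holomorphic functions on $\Delta$ is bounded on a smaller disc.

(ii) Let $|F|\le C_0|O|$ on $\Delta^+$, with $C_0$ fixed. Let $\chi$ be holomorphic on $\Delta$ and real on $\R$, and assume that $Fe^{i\chi}$ is tame. Then $|Fe^{i\chi}|\le C_0|O|e^{C\eta}$ on a smaller half-disc, where $C$ depends only on $C_0$ and on the tame bound.
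\end{lem}

\begin{proof}
By the Levinson--Domar theorem \cite{Do}, a subharmonic function on $\Delta$ which is at most $C|\eta|^{-N}$ is bounded above on each smaller disc, by a constant depending only on $C$, $N$ and the discs. The mean value inequality turns a tame bound into such a pointwise bound, which gives (i). For (ii), $\log^+|Fe^{i\chi}/(C_0O)|$ tends to zero on $\R$, so its extension by zero is subharmonic. It is therefore bounded, and then $O(\eta)$ by the maximum principle.
\end{proof}

For a controlled $F\not\equiv0$, let $\omega(F)=\limsup_{\eta\to0}\eta\log|F(E_0+i\eta)|\le0$. It measures the point mass at $E_0$ of the singular inner factor of $F$. The canonical factorization (see \cite{Ga}) gives the following facts.
\begin{itemize}
\item We have $\omega(FG)=\omega(F)+\omega(G)$, which extends $\omega$ to quotients, and $\omega(F+G)\le\max(\omega(F),\omega(G))$.
\item As $r\to0$, $r\log|F(E_0+r\zeta)|\to\omega(F)P(\zeta)$ in $L^1_{loc}(\C_+)$.
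\item We have $|F|\le C|O|e^{\omega(F)(P-C\eta)}$. Hence for a controlled sequence,
\begin{equation}\label{lsc}
\omega(\lim F_j)\le\liminf\omega(F_j).
\end{equation}
\item Let $F$ be a quotient of controlled functions, holomorphic and unimodular at the real points $E\ne E_0$ near $E_0$. If $\omega(F)=0$, then $F$ is pure at $E_0$.
\end{itemize}

\subsection{The Green function between two distant points}\label{green}
We call the channel $n$ \emph{open} if $n<E_0$. For such $n$, let
\[
\lambda_n=\frac d{dE}(vk_n+4k_n^3)\Big|_{E_0}=6k_n+\frac v{2k_n},\qquad k_n=\sqrt{E_0-n}>0 .
\]
A finite set $S$ of open channels is \emph{dominant} if $\lambda_n<\lambda_{n'}$ for all $n\in S$ and all open $n'\notin S$. A pair of points $(q,p)$ is \emph{admissible} if $T=t_p-t_q$ is large and $(x_p-x_q)/T$ is close to $v$. All the bounds below are uniform over admissible pairs. We write
\[
\Theta_n=\Theta(p;k_n)-\Theta(q;k_n),\quad\delta_n(p)=\delta(p;k_n),\quad f_n(p)=e^{iny}f[u^p](k_n),\quad f_n^*(p)=e^{-iny}f^*[u^p](k_n),
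\]
with $k_n=k_n(E)$, and $c_n=i/(4\pi k_n)$. We also set $\Theta_S=\sum_S\Theta_n$, $\delta_S=\prod_S\delta_n$ and $a_S=\prod_Sa(U;k_n)$. By \eqref{Phi}, for any finite set of open channels, $\im\Theta_n/(|\eta|T)$ is as close to $\lambda_n$ as we wish on $\Delta$.

Choose $B>0$ and $\Delta$ so that $b_n<B$ on $\Delta$ for $n\le E_0$, $b_n>B$ for $n>E_0$, and $R_B(E)$ has no pole in $\Delta\setminus\{E_0\}$. By Lemma~\ref{evol}, there is a power $\varpi$ of $z$ such that $\varpi R_B$ is holomorphic at all times. We can take $\varpi=1$ unless $E_0$ belongs to a discrete set. For $g,g'\in C_c^\infty$, let $g_q,g'_p$ be their translates by $x_q,x_p$, and put
\[
G(g,g')=\big\langle\cU(t_p,t_q)(R-R_B)g_q,g'_p\big\rangle,\qquad r(g,g')=\big\langle\cU(t_p,t_q)R_Bg_q,g'_p\big\rangle .
\]

\begin{lem}\label{expand}
Let $\Lambda\ge2$ and $J=\{n\text{ open}:\lambda_n<\Lambda\}$. On $\Delta\setminus\R$,
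\begin{equation}\label{exp}
G(g,g')=\sum_{n\in J}c_ne^{i\Theta_n}\frac{\delta_n(p)}{\delta_n(q)}\langle f_n(p),g'\rangle f_n^*(q)[g]+Y,
\end{equation}
where $e^{(\Lambda-1)|\eta|T}Y$ is tame, and bounded along subsequences off a discrete set.
\end{lem}

\begin{proof}
Fix $n_0\ll0$ and let $b$ be the weight $b^-$ attached to $k_{n_0}$. By Lemmas~\ref{jost} and \ref{evol} and by \eqref{norm}, $R_b-R_B$ contributes the terms of \eqref{exp} for $n_0\le n\le E_0$. The open channels outside $J$ can be put in $Y$. So can the channel $n=E_0$ if $E_0\in\Z$, because by \eqref{Phi},
\[
\im\Theta_n\ge\tfrac v4Tb_n-Cb_n|k_n|^{-4},\qquad b_n\ge|\eta|/(2|k_n|),
\]
and $k_n$ is small on $\Delta$.

It remains to bound $F(t)=\cU(t,t_q)(R-R_b)g_q$, which lies in $L^2+L^2_b$ and solves $(L-E)F=0$. Let $\rho=1+\tanh b(x-x(t))$, where $x(t)$ runs along the segment from $q$ to $p$. For $\tilde\rho=\rho$ or $\rho_x$, the imaginary part of $\langle(L-E)F,\tilde\rho F\rangle=0$ reads
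\[
\eta\iint\tilde\rho|F|^2=\im\iint\tilde\rho_x\overline FF_x .
\]
Let $K=|\eta|/(2b)$, so that $K\ge|\re k_{n_0}|$. Since $|\rho_{xx}|\le2b\rho_x$, the two identities give successively
\[
K^2\iint\rho_x|F|^2\le\iint\rho_x|F_x|^2,\qquad K|\eta|\iint\rho|F|^2\le\iint\rho_x|F_x|^2 .
\]
As $\rho_t\le0$, \eqref{kato} and \eqref{gn} yield $\frac d{dt}\iint\rho|F|^2\le-5K|\eta|\iint\rho|F|^2$, provided $|n_0|$ is large in terms of the $Z^1$ bound. The initial value is tame, and we may assume $K\ge\Lambda$. This completes the proof.
\end{proof}

\begin{lem}\label{minors}
Let $g_1,\dots,g_m,g'_1,\dots,g'_m\in C_c^\infty$ and $\det G=\det\big(G(g_i,g'_{i'})\big)$.

(i) The functions $\varpi G$ and $\varpi^m\det G$ are controlled.

(ii) If $S$ is dominant and $|S|=m$, then $\varpi^me^{-i\Theta_S}\det G$ is controlled. As $T\to\infty$, it has the same limits as
\begin{equation}\label{lead}
\varpi^m\Big(\prod_Sc_n\Big)\frac{\delta_S(p)}{\delta_S(q)}\,\det\langle f_n(p),g'_i\rangle\,\det f_n^*(q)[g_i].
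\end{equation}
\end{lem}

\begin{proof}
We have $|G+r|\le C/|\eta|$, and $G$ is tame by Lemma~\ref{expand}. So $\varpi r$ is bounded, by Lemma~\ref{PL}(i). This is where we use that $R_B$ continues across the real axis.

Let $H$ be the $2m\times2m$ matrix of $R(E)$, at time $t_p$, on the vectors $g'_{i,p}$ and $\cU(t_p,t_q)g_{i,q}$, plus any fixed real diagonal matrix. Its diagonal blocks are the matrices of the resolvents of $u^p$ and $u^q$, up to this shift. One off-diagonal block is $G+r$. Since $\im H\ge0$, the determinant $O=\det(1-iH)$ is a product of $2m$ Schur complements with real part at least $1$. Moreover $(1-iH)^{-1}$ and $2(1-iH)^{-1}-1$ are contractions. By Jacobi's formula for the minors of an inverse matrix, all the minors of $H$ are $O(|O|)$, and
\begin{equation}\label{sharp}
|\det(G+r)|\le2^{-m}|O| .
\end{equation}
This gives (i). Take $\Lambda>2+\max_S\lambda_n$ and expand $\det G$ using \eqref{exp}. We find that $\varpi^me^{-i\Theta_S}\det G$ equals \eqref{lead} plus $e^{-c\eta T}$ times a tame function. Then (ii) follows from Lemma~\ref{PL}(ii).
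\end{proof}

For each open $n$ we fix $g_n=e^{iny}h_n(x)\in C_c^\infty$ such that, at $E=E_0$,
\[
\Big|\int h_ne^{-ik_nx}dx\Big|^2=\frac{2k_n}\pi,\qquad\int h_ne^{ik_nx}dx=0 .
\]
At free limit points and with these test functions, the determinants in \eqref{lead} are holomorphic and nonzero near $E_0$.

\begin{prop}\label{dom}
If $S$ is dominant, $a_S$ is holomorphic near $E_0$ and unimodular on $\R$.
\end{prop}

\begin{proof}
We use the pairs $(q,p)=(p_j^-,p_{j'}^+)$ and $(p_j^+,p_{j'}^-)$, with $j'$ much larger than $j$. By \eqref{sides}, $\delta_S(p)/\delta_S(q)$ tends to $a_S^{-1}$ and to $a_S$ respectively. By Lemma~\ref{minors}, both $\varpi^ma_S^{\pm1}$ are controlled, and so $\omega(a_S)=0$. Dominance is an open condition on $E_0$. It is therefore enough to prove that $|a_S|\to1$ at $E_0$ when $\varpi=1$, and to apply the reflection principle.

We first claim that $r\to0$ uniformly near $E_0$. The function $G+r$ is the Stieltjes transform of a measure dominated by the geometric mean of two spectral measures, one for $u^q$ and one for $u^p$. These converge weakly to free spectral measures. Hence any limit measure is absolutely continuous. On the other hand $G\to0$ by \eqref{exp}, and $\varpi r$ is bounded. So the Stieltjes transform of the limit measure continues meromorphically across $\R$, near every real point. The measure is therefore zero, which proves the claim.

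Take the test functions $g_n$, $n\in S$, at both points. By \eqref{sharp}, $|\det G|\le(2^{-m}+o(1))|O|$. By Lemma~\ref{PL}(ii),
\[
|e^{-i\Theta_S}\det G|\le(2^{-m}+o(1))|O|e^{C\eta}.
\]
The free resolvent is diagonal on the $g_n$, and its entries have imaginary part $1$ at $E_0$. We choose the real diagonal shift to cancel their real parts at $E_0$. Since $G+r\to0$, the limit of $O$ is then equal to $4^m$ at $E_0$. Also $c_n\langle f_n,g_n\rangle f_n^*[g_n]$ tends to a function equal to $2i$ at $E_0$. By \eqref{lead} we get $2^m\limsup_{E\to E_0}|a_S^{\pm1}|\le2^{-m}4^m$, as desired.
\end{proof}

Let $n_1$ be open and $S=\{n:\lambda_n<\lambda_{n_1}\}$. If no other channel has the same $\lambda$, then $S$ and $S\cup\{n_1\}$ are dominant, and $a(U;k_{n_1})$ is holomorphic and unimodular at $E_0$. Otherwise there is exactly one such channel $n_2$, and $12k_{n_1}k_{n_2}=v$. This resonance occurs only when $k_{n_1}$ belongs to a discrete subset of $(0,\infty)$.

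\subsection{The resonant points}
We first need bounds which hold at all points of space-time.

\begin{lem}\label{hardy}
There are meromorphic functions $\gamma_n\not\equiv0$, $n\in J$, and a controlled $Q\not\equiv0$, all independent of the points, with the following property. Set
\[
d_n(p)=\gamma_n\delta_n(p),\qquad\tf_n(p)=d_n(p)f_n(p),\qquad\tf_n^*(p)=c_nf^*_n(p)/d_n(p).
\]
Then $\langle\tf_n(p),g'\rangle$ and $Q\tf_n^*(p)[g]$ are controlled, uniformly in $p\in\R^2$. Moreover $e^{-i(\Lambda-1)TE}QY$ is controlled.
\end{lem}

\begin{proof}
The set $\{n\}$ is dominant for the speed $v'=12k_n(E_0)^2$. Choose free sequences with $x/t\to v'$ and $t\to-\infty$, respectively $t\to+\infty$. Let $\delta_n^{\rm past}$ and $\delta_n^{\rm fut}$ be the limits of $\delta_n$ along them. Any fixed $p$ forms admissible pairs with the far terms of these sequences. By Lemma~\ref{minors} with $m=1$,
\[
\varpi\,\frac{\delta_n(p)}{\delta_n^{\rm past}}\langle f_n(p),g'\rangle\qquad\text{and}\qquad\varpi\,\frac{\delta_n^{\rm fut}}{\delta_n(p)}f_n^*(p)[g]
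\]
are controlled uniformly in $p$. Take $\gamma_n=\varpi/\delta_n^{\rm past}$. Then $\gamma_n\delta_n^{\rm fut}$ is controlled, and we take $Q=\varpi\prod_J\gamma_n\delta_n^{\rm fut}$. Now $QY$ is controlled by \eqref{exp} and Lemma~\ref{minors}(i). The last claim follows from Lemma~\ref{PL}(ii).
\end{proof}

The limits $d_n^\pm=\gamma_n\delta_n^\pm$ are controlled, and $a(U;k_n)=d_n^-/d_n^+$.

\begin{prop}\label{atom}
In the resonant case, $\omega\big(a(U;k_{n_1})\big)=0$.
\end{prop}

\begin{proof}
Let $S_i=S\cup\{n_i\}$, $S_{12}=S_1\cup S_2$ and $m=|S|+1$. The sets $S$ and $S_{12}$ are dominant. We take $\Lambda>\lambda_{n_1}+2$. We write $\tf_{S'}=\bigwedge_{S'}\tf_n$, $\tf^*_{S'}=\bigwedge_{S'}\tf_n^*$ and $d_{S'}=\prod_{S'}d_n$.

\emph{Step 1: two leading terms.} Fix $q=p_{j_0}^+$ with $j_0$ large, and let $p=p_j$ with $j\to\infty$. At $q$ we use the test vectors
\[
\sigma_0=\bigwedge\nolimits_Sg_n,\qquad\sigma_1=\sigma_0\wedge(g_{n_1}+g_{n_2}),\qquad\sigma_2=\sigma_0\wedge(g_{n_1}-g_{n_2}).
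\]
At $p$ we use any $\tau\in\bigwedge^mC_c^\infty$. The functions $F_i=\langle\tf_{S_i}(p),\tau\rangle$ form controlled sequences, with limits $F_i^\tau$. The functions
\[
\alpha_i=(\varpi Q)^m\tf^*_{S_1}(q)[\sigma_i],\qquad\beta_i=(\varpi Q)^m\tf^*_{S_2}(q)[\sigma_i]\qquad(i=1,2)
\]
are controlled, do not depend on $j$, and are nonzero for $j_0$ large. By Sylvester's identity,
\[
\mathcal D:=\alpha_1\beta_2-\alpha_2\beta_1=\pm2(\varpi Q)^{2m}\mathcal D_1\mathcal D_2,\qquad
\mathcal D_1=\tf_S^*(q)[\sigma_0],\quad\mathcal D_2=\tf^*_{S_{12}}(q)[\sigma_0\wedge g_{n_1}\wedge g_{n_2}],
\]
and these are nonzero as well. By symmetry we may assume $\omega(\beta_1)\ge\omega(\beta_2)$.

Let $\theta=(\Theta_{n_1}-\Theta_{n_2})/2$. Let $X_i$ be the minor of $G$ on $(\sigma_i,\tau)$, multiplied by $\varpi^me^{-i(\Theta_{S_1}+\Theta_{S_2})/2}$. By Lemmas~\ref{minors} and \ref{hardy},
\begin{equation}\label{two}
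|X_i|\le C\eta^{-N}e^{C\eta T},\qquad Q^mX_i=Z_i+O(\eta^{-N}e^{-c\eta T}),\qquad Z_i=\alpha_iF_1e^{i\theta}+\beta_iF_2e^{-i\theta}.
\end{equation}
Moreover $\theta'/T$ converges on $\Delta$ to a holomorphic function $\vartheta\not\equiv0$, and $\vartheta(E_0)=0$.

\emph{Step 2: the scale $T^{-1/2}$.} For a sequence $V$ of holomorphic functions, let $[V]$ be the limit in $L^1_{loc}(\C_+)$ of $T^{-1/2}\log|V(E_0+\zeta/\sqrt T)|$. For the sequences below these subharmonic functions are locally bounded above. So the limit exists after extraction, and it is subharmonic or $-\infty$ \cite[Theorem 4.1.9]{Ho}. It is additive on products. By Hartogs' lemma and Cauchy's estimate, $[V_1+V_2]\le\max([V_1],[V_2])$ and $[V']\le[V]$. A fixed controlled function $V$ has $[V]=\omega(V)P$. Also $[e^{\pm i\theta}]=0$, because $\vartheta(E_0)=0$.

The first bound in \eqref{two} gives $[X_i]\le C\im\zeta$, and the second gives $[X_i]\le-m\omega(Q)P(\zeta)$. By the maximum principle, $[X_i]\le0$. Since $\im\zeta=|\zeta|^2P(\zeta)$, \eqref{two} now shows that for some $\zeta_0>0$,
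\[
[Z_i]\le m\omega(Q)P\qquad\text{on }|\zeta|>\zeta_0 .
\]
We have $\mathcal DF_1e^{i\theta}=\beta_2Z_1-\beta_1Z_2$. Hence $[F_1]\le\big(\omega(\beta_1)+m\omega(Q)-\omega(\mathcal D)\big)P$ there.

\emph{Step 3: the Wronskian.} Let $W$ be the Wronskian, in the variable $E$, of $\alpha_1F_1e^{i\theta}$ and $Z_1$. By Step 2,
\begin{equation}\label{W}
[W]\le\omega_0P\quad\text{on }|\zeta|>\zeta_0,\qquad\omega_0=\omega(\alpha_1\beta_1)-\omega(\mathcal D_1\mathcal D_2).
\end{equation}
On the other hand the exponentials cancel in $W$:
\[
W=(\alpha_1F_1)(\beta_1F_2)'-(\alpha_1F_1)'(\beta_1F_2)-2i\theta'\alpha_1\beta_1F_1F_2 .
\]
Hence $|W|/T\le C\eta^{-N}$, and $W/T\to W_\infty=-2i\vartheta\alpha_1\beta_1F_1^\tau F_2^\tau$.

We claim that $\omega(W_\infty)\le\omega_0$. We may assume $\omega_0<0$. For $h$ large, the disc $\{P(z)>h\}$ lies in $\Delta^+$, and $\eta>h|z|^2$ on it. So $V=-\log|z^{2N}W/(CT)|$ is nonnegative and superharmonic there. In the variable $\xi=-1/z-ih$ this disc is the upper half-plane. By \eqref{W} and Hartogs' lemma, $V\ge(|\omega_0|-o(1))\im\xi$ on compact subarcs of the semicircle $|\xi|=\sqrt T/(2\zeta_0)$. The minimum principle in the half-disc gives $\liminf V\ge|\omega_0|\im\xi$ at every fixed $\xi$. This proves the claim. Therefore
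\begin{equation}\label{key}
\omega(F_1^\tau)+\omega(F_2^\tau)\le-\omega(\mathcal D_1)-\omega(\mathcal D_2).
\end{equation}

\emph{Step 4: removing $q$.} Apply Lemma~\ref{minors}(ii) to $S$, with $p=p_j^+$ and $j\to\infty$. We find that $\varpi^{|S|}d_S^+\mathcal D_1$ is controlled, uniformly in $j_0$. As $j_0\to\infty$, it converges to a nonzero function holomorphic on $\Delta$. By \eqref{lsc}, $-\omega(\mathcal D_1)\le\omega(d_S^+)+o(1)$. The same holds for $\mathcal D_2$ and $S_{12}$. The left side of \eqref{key} does not depend on $j_0$, so
\[
\omega(F_1^\tau)+\omega(F_2^\tau)\le\omega(d^+_S)+\omega(d^+_{S_{12}})=\omega(d^+_{S_1})+\omega(d^+_{S_2}).
\]
Given $\tau_1$ and $\tau_2$, all but at most two values $s\ne0$ are such that $\tau=\tau_1+s\tau_2$ satisfies $\omega(F_i^\tau)\ge\omega(F_i^{\tau_i})$ for $i=1,2$. So the last inequality also holds for $\omega(F_1^{\tau_1})+\omega(F_2^{\tau_2})$.

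Now let $\tau_i=\bigwedge_{S_i}g_n$, and translate $\tau_1$ to $x=-\infty$ and $\tau_2$ to $x=+\infty$. By \eqref{norm}, up to phases which are holomorphic on $\Delta$, this amounts to translating the points $p_j$. The resulting functions are uniformly controlled, by Lemma~\ref{hardy}. They converge to $d^-_{S_1}$ and $d^+_{S_2}$, times nonvanishing holomorphic factors. By \eqref{lsc}, $\omega(d^-_{S_1})\le\omega(d^+_{S_1})$, that is, $\omega(a_{S_1})\le0$. Exchanging the translations gives $\omega(a_{S_2})\le0$. But $a_{S_1}a_{S_2}=a_Sa_{S_{12}}$, and $\omega(a_S)=\omega(a_{S_{12}})=0$ by Proposition~\ref{dom}. Hence $\omega(a_{S_1}/a_S)=0$.
\end{proof}

\subsection{End of the proof}
By Propositions~\ref{dom} and \ref{atom}, $a=a(U;\cdot)$ is pure at every $k>0$. The symmetry $y\to-y$ of \eqref{KP} changes $a(k)$ into $\overline{a(-\bar k)}$, so the same holds for $k<0$.

Let $A$ be the product \eqref{prod} for $U$. Then $a/A$ has no zero or pole in $\C_+$, and it is pure on $\R\setminus\{0\}$. By reflection it extends to $\C\setminus\{0\}$ in the form $e^{ih}$, with $h$ holomorphic and real on $\R$. Since $(a/A)^{\pm1}$ are tame, the Levinson--Domar theorem on dyadic annuli shows that $\im h$ grows polynomially in $|k|+1/|k|$. So $h$ is a Laurent polynomial.

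By \eqref{large}, \eqref{qas} and \eqref{Aas}, $a/A\to1$ as $k\to i\infty$. So we may assume that $h$ contains only negative powers. In the sector of \eqref{small}, the mean of $\log^+|a/A|$ on $|k|\sim r$ is $o(r^{-3})$, because $D^+$ is holomorphic at $k=0$. As $\im k^{-n}$ changes sign in this sector for $n\ge3$, we get $h=h_1/k+h_2/k^2$.

Let $\kappa_n=\sqrt{\kappa^2+n}$ with $\kappa$ large. By \eqref{a} and \eqref{large}, the following sum telescopes:
\[
\sum_{n\ge0}(\log a+\mathfrak q)(i\kappa_n)=\log D(i\kappa)=O(\kappa^{-6/5}).
\]
By \eqref{qas} and \eqref{Aas}, its general term is
\[
\frac{h_1}{\kappa_n}-\frac{ih_2}{\kappa_n^2}+\frac{M(U)-\sum\mu(k_\alpha)+o(1)}{16\pi\kappa_n^3}.
\]
Convergence of the series forces $h_1=h_2=0$, so $a=A$. Since $\sum\kappa_n^{-3}\sim2/\kappa$, we also get $M(U)=\sum\mu(k_\alpha)$. This proves (i).

For (ii), we use the profile decomposition of the bounded sequence $u(t_j)$ in $Z^1$ with respect to translations in $x$. It rests, as in \cite{dBS}, on the fact that a bounded sequence in $Z^1$ whose mass on unit strips tends uniformly to zero tends to zero in $L^q$, $2<q<6$. The profiles with $\lim x_j^\alpha/t_j\le0$ do not contribute in $x>\eps t_j$. The others are multi-solitons by (i). This completes the proof of Theorem~\ref{main}.\qed

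\section{Proof of the results on nondegenerate data}\label{s5}

\begin{lem}\label{one}
A multi-soliton $U$ whose only eigenvalue is $k$, of multiplicity one, is a translate of $S_k$.
\end{lem}

\begin{proof}
We have $D^+(k)\ne0$, and $a$ has a simple zero at $k$. As $\psi\otimes\psi^*$ has a pole there, Lemma~\ref{jost} shows that $\varphi=\psi(k)$ is a nonzero eigenfunction. Let $\Psi=e^{-ik^2y}\varphi$ and $\tau=\int_x^\infty|\Psi|^2dx'$. As $s\to+\infty$ we have $a(U^s_+)\to1$ and $f[U^s]\to e$, locally in $C_yL^2_x$. Hence $\tau>0$, and $\tau=e^{-2x\im k+o(x)}$ as $x\to+\infty$, locally uniformly in $y$.

If $\im l>0$, then $D^-(l)\neq0$ and $a$ has a simple pole at $l$. In the same way $\psi$ has a simple pole at $l$, with residue proportional to $e^{iy}\varphi$. Letting $s\to-\infty$, we get $\tau=e^{-2x\im l+o(x)}$ as $x\to-\infty$.

Approximate $U$ in $L^2\cap L^3$ by $u_j\in C_c^\infty$, with eigenvalues tending to $k$ and eigenfunctions tending to $\varphi$. Then $\tau_j\to\tau$ locally uniformly. By Lemma~\ref{darboux}, $w_j=u_j+2\partial_x^2\log\tau_j\to0$ in $L^2$. A direct computation shows that $\Psi_j/\tau_j$ solves the Schr\"odinger equation with potential $w_j$. Hence $\hat\Psi=\Psi/\tau$ satisfies
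\[
i\hat\Psi_y+\hat\Psi_{xx}=0,\qquad\partial_x(1/\tau)=|\hat\Psi|^2,\qquad U=2\partial_x^2\log(1/\tau).
\]
Its Floquet multiplier is $e^{-2\pi i\bar k^2}$, so it is a series of exponentials $e^{i\zeta x-i\zeta^2y}$ with $\zeta^2\in\bar k^2+\Z$.

If $\im l>0$, the asymptotics of $\tau$ leave exactly the terms $\zeta=\bar k$ and $\zeta=\bar l$, and $1/\tau=\int_{-\infty}^x|\hat\Psi|^2$. Computing this integral gives a translate of $S_k$. If $k=i\kappa$ with $\kappa\le1$, we use that $\hat\Psi\in L^2(x<0)$, which leaves only $\zeta=\bar k$. The phase of $\Psi$ is then independent of $x$, so $\tau_y=0$. Thus $1/\tau=C_1+C_2e^{2\kappa x}$, with $C_1>0$ since $U\ne0$, and $U$ is a translate of $Q_\kappa$.
\end{proof}

\begin{lem}\label{speed}
Let $u_0$ be nondegenerate and let $k$ be one of its eigenvalues. There is $x_k(t)$ with $x_k(t)/t\to v(k)$ as $t\to+\infty$, such that a weak limit of $u(t_j,\cdot+x_j)$ has the eigenvalue $k$ if and only if $x_j-x_k(t_j)$ is bounded.
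\end{lem}

\begin{proof}
As in Lemma~\ref{one}, $\varphi(t)=\psi(t;k)\ne0$, and the Riesz projection at $k^2$ is $\Pi=\varphi\otimes\varphi^*$, where $\varphi^*$ is a fixed multiple of the residue of $\psi^*$ at $k$. Fix $\im l<b'<b''<\im k$. By Lemma~\ref{evol} and Section~\ref{s2}, $\Pi(t)$ is bounded on $L^2_{b'}$ and $L^2_{b''}$, uniformly in $t$.

Choose $x_k(t)$ so that the translate of $\varphi(t)$ by $x_k(t)$ has the same norm $n(t)$ in both spaces. The translates of $\varphi/n$ and $n\varphi^*$ are then bounded in $L^2_{b'}\cap L^2_{b''}$ and in $L^2_{-b'}\cap L^2_{-b''}$ respectively. So their product decays exponentially, and they are locally compact because they are eigenfunctions. Since $\varphi^*[\varphi]=1$, the translates of $\Pi(t_j)$ by $x_j$ have a nonzero limit exactly when $x_j-x_k(t_j)$ is bounded. This gives the second claim.

It also shows that, on a large fixed window around $p=(t,x_k(t))$, the norms of $\varphi$ and $\varphi^*$ are comparable to $n$ and $1/n$. We estimate these norms by \eqref{norm} and Cauchy's formula on arbitrarily small circles around $k$. With $\ell=t+|x_k(t)|$ we get
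\[
\log n(t)=-\im\Theta(p;k)+o(\ell).
\]
The residue of $\psi(t)$ at $l$ is a nonzero multiple of $e^{iy}\varphi(t)$. By Lemma~\ref{evol} the factor does not depend on $t$. The same argument at $l$ therefore gives $\log n(t)=-\im\Theta(p;l)+o(\ell)$. By \eqref{Phi} we conclude that $x_k(t)\im(k-l)+4t\im(k^3-l^3)=o(\ell)$, which is the first claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nondeg}]
By Theorem~\ref{main}, a nonzero profile with positive speed is a multi-soliton, so it has some eigenvalue $k_\alpha$. The speeds being distinct, Lemma~\ref{speed} shows that it has no other one and that it lies at bounded distance from $x_{k_\alpha}(t)$. By Lemma~\ref{one} it is a translate of $S_{k_\alpha}$. Conversely, every weak limit along $x_{k_\alpha}(t)$ is of this form. We can thus choose $x_\alpha(t)=x_{k_\alpha}(t)+O(1)$ and $y_\alpha(t)$ such that $u(t,\cdot+x_\alpha(t),\cdot+y_\alpha(t))\rightharpoonup S_{k_\alpha}$.

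After subtracting the first $A$ solitons, every profile with positive speed has mass at most $\sup_{\alpha>A}\mu(k_\alpha)$. This tends to zero by Theorem~\ref{mass}, and we conclude as in Theorem~\ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{near}]
For $Q_\kappa$ the channels decouple, and $a(k)=e^{2i\kappa/k}(k-i\kappa)/(k+i\kappa)$. As $\kappa<1$, $i\kappa$ is a simple zero of $D$. By Hurwitz's theorem every potential close to $Q_\kappa$ has exactly one eigenvalue near $i\kappa$.

By Theorem~\ref{orb}, $u(t,\cdot+x(t))$ stays close to $Q_\kappa$, where $x(t)$ is defined by the condition that $u(t,\cdot+x(t))$ be orthogonal to $Q_\kappa'$. Differentiating this condition shows that $x'(t)$ is close to $4\kappa^2$. So Theorem~\ref{main} applies to every weak limit, and the eigenvalue of this limit near $i\kappa$ must be $k_0$. The last assertion follows from Lemmas~\ref{one} and \ref{speed}.
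\end{proof}

\end{document}
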